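\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{msqt}[theorem]{Malnormal Special Quotient Theorem}

\begin{document}

\title{Long Dehn fillings of special groups:\\ Closed walls and finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Dehn filling of a relatively hyperbolic group kills a normal subgroup
of each peripheral subgroup. Wise's Malnormal Special Quotient Theorem
says that virtual specialness survives fillings which satisfy a
divisibility condition. Agol and Wise asked whether it is enough for the
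filling to be long. This is known to fail for virtually free peripheral
subgroups.

We show that it is enough when the peripheral subgroups are virtually
abelian. As an application, in every dimension, all sufficiently long
Dehn fillings of a cusped arithmetic hyperbolic manifold have residually
finite fundamental group and a finite cover with positive first Betti
number.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group which is hyperbolic relative to
infinite subgroups $P_1,\dots,P_r$. Given normal subgroups
$N_i\lhd P_i$, the \emph{Dehn filling} $\bar G=G(N_1,\dots,N_r)$ is the
quotient of $G$ by the normal closure of the $N_i$. It is
\emph{peripherally finite} if every $P_i/N_i$ is finite. A statement
holds for \emph{all sufficiently long} fillings if there is a finite set
$\Phi\subset G\setminus\{1\}$ such that it holds whenever every $N_i$
misses $\Phi$. Thurston's hyperbolic Dehn surgery theorem extends to
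groups in this form \cite{Osin,GM08}.

We call a group \emph{virtually special} if it has a subgroup of finite
index which is the fundamental group of a compact special cube complex
\cite{HW}. Such groups are linear, and hence residually finite. A
central ingredient in Agol's proof of the Virtual Haken Conjecture
\cite{Agol} is that some fillings preserve this property. The theorem is
due to Wise \cite{WiseBook}, and in this generality to Einstein
\cite{Einstein}.

\begin{msqt}
If $G$ is virtually special, there are subgroups $\dot P_i\le P_i$ of
finite index such that every peripherally finite filling with
$N_i\le\dot P_i$ is hyperbolic and virtually special.
\end{msqt}

The condition $N_i\le\dot P_i$ is about divisibility rather than length.
When $P_i=\langle\gamma\rangle$, it lets us kill $\gamma^n$ only for the
multiples $n$ of some integer. When $P_i=\Z^k$, it may exclude every
primitive element, and so every filling that produces a manifold. In the
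setting of Wise's original theorem, Agol \cite{AgolICM} and Wise
\cite{WiseICM} asked:

\begin{question}
If $G$ is virtually special, are all sufficiently long peripherally
finite fillings of $G$ virtually special?
\end{question}

Lubotzky, Manning and Wilton \cite{LMW} showed that the general answer is
no. Their peripheral subgroups are virtually free, and they use expanders
to get long fillings with Property (T). That leaves the case of virtually
abelian peripheral subgroups, which is the one that comes from cusped
hyperbolic manifolds. We settle it here. Recall that a group is
\emph{large} if a subgroup of finite index maps onto a free group of
rank two.

\begin{theorem}\label{main}
Let $G$ be virtually special, not virtually abelian, and hyperbolic
relative to infinite virtually abelian subgroups $P_1,\dots,P_r$. Then
the following hold for all sufficiently long fillings $\bar G$.
\begin{enumerate}
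\item If every $P_i/N_i$ is finite or virtually $\Z$, then $\bar G$ is
hyperbolic and virtually special.
\item In all cases, $\bar G$ is residually finite and large.
\end{enumerate}
\end{theorem}

Let $M$ be a finite-volume hyperbolic $n$-manifold with torus cusps,
where $n\ge3$. A \emph{slope} is a primitive element $\alpha_i$ of a cusp
group. Gluing in copies of $D^2\times T^{n-2}$ to kill one slope on each
cusp gives a closed manifold $M(\alpha_1,\dots,\alpha_r)$. For long
slopes these manifolds are aspherical and carry Einstein metrics
\cite{Anderson,Bamler}. When $n\ge4$ they contain essential tori and are
not hyperbolic, so there is no holonomy representation to supply finite
covers.

\begin{corollary}\label{manifolds}
Suppose $\pi_1(M)$ is virtually special. After excluding finitely many
slopes on each cusp, every $M(\alpha_1,\dots,\alpha_r)$ has residually
finite fundamental group, and has finite covers with arbitrarily large
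first Betti number.
\end{corollary}

The hypothesis holds if $\pi_1(M)$ is commensurable with a right-angled
reflection group. It also holds for every arithmetic $M$, by
\cite{BHW,WiseBook}; see \cite{PS}. Cyclic fillings give a second
application.

\begin{corollary}\label{orders}
Let $G$ be a non-elementary virtually special hyperbolic group. Let
$\gamma_1,\dots,\gamma_r$ be elements of infinite order, no two of which
have conjugate non-trivial powers. Assume that each
$\langle\gamma_i\rangle$ is normal in the maximal virtually cyclic
subgroup containing it, as is automatic if $G$ is torsion-free. Then
there is an $n_0$ such that, for all $n_1,\dots,n_r\ge n_0$, the group
$G/\langle\!\langle\gamma_1^{n_1},\dots,\gamma_r^{n_r}\rangle\!\rangle$
is virtually special, and has a finite quotient in which each $\gamma_i$
has order exactly $n_i$.
\end{corollary}

Our problem is analogous to one studied by Dunfield and Thurston
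\cite[\S\S7--8]{DT}, and parts of our argument resemble theirs. They map
the group of a filled 3-manifold onto a quotient in which the whole
peripheral subgroup has become finite. They realize that quotient by a
complex with a cone point, and pull back homology from a cover which
unwraps the cone point. For triangle groups they find this cover by
controlling the order of the peripheral element in a congruence quotient.
Corollary~\ref{orders} generalizes that step, which is their Lemma~8.2.
Our complex with cone points will be cubical, and non-positive curvature
will do the work of their Euler characteristic count. We use the orders
of peripheral elements in congruence quotients to build the complex.

Some cases of Theorem~\ref{main} were already accessible. For cusped
3-manifolds, the complex we need comes from the closed quasi-Fuchsian
surfaces of Cooper and Futer \cite{CF}; see Einstein and Groves
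\cite{EG}. Cyclic fillings of free groups, and many other cyclic
fillings, can be treated by small cancellation \cite{WiseSC,WiseBook}
and Agol's theorem. We know of no earlier general result. For a cusped
arithmetic manifold of dimension at least five, the difficulty is that
every totally geodesic hypersurface of finite volume has cusps.

\subsection*{Outline of the paper}

In Section~\ref{transfer} we deduce the results above from the existence
of one cube complex for $G$. Section~\ref{cubes} builds this complex from
\emph{closed walls}, which play the role of closed quasi-Fuchsian
surfaces.

Sections~\ref{setup}--\ref{lemmas} construct the closed walls. As in the
3-dimensional work of Masters and Zhang \cite{MZ} and Baker and Cooper
\cite{BC}, we assemble them from pieces of walls that do run into the
cusps. The new step is to choose the pieces at random in a congruence
cover. The cusps of such a cover have width at least a fixed power of its
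degree. As a result, a random set of hyperplanes can cut every cusp into
boxes, while only a bounded number of them pass through any ball of a
given radius.

\section{Transferring finite covers via Dehn filling}\label{transfer}

From now on $G$ is as in Theorem~\ref{main}. Everything follows from:

\begin{theorem}\label{complex}
The group $G$ acts cocompactly on a CAT(0) cube complex $Y$ with finite
edge stabilizers. Each $P_i$ is the stabilizer of a vertex $y_i$, and the
vertices outside the orbits of the $y_i$ have finite stabilizers.
\end{theorem}

This action is relatively geometric in the sense of \cite{EG}. The
additional fact that edge stabilizers are finite is what removes the
divisibility condition. We need two known theorems.

\begin{theorem}[Osin \cite{Osin}; see also \cite{GM08}]\label{osin}
Let $\Gamma$ be hyperbolic relative to $Q_1,\dots,Q_r$, and let $S$ be a
finite subset of $\Gamma$. For all sufficiently long fillings
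$\bar\Gamma$, the set $S$ and the groups $Q_i/N_i$ inject into
$\bar\Gamma$, and $\bar\Gamma$ is hyperbolic relative to the $Q_i/N_i$.
\end{theorem}

\begin{theorem}[Agol \cite{Agol}, Groves--Manning \cite{GM23}]\label{agol}
A hyperbolic group which acts cocompactly on a CAT(0) cube complex, with
quasiconvex and virtually special cell stabilizers, is virtually special.
\end{theorem}

For peripherally finite fillings we use only Agol's case, where the
stabilizers are finite. The next lemma is an easy instance of the filling
technique of \cite{GM23}.

\begin{lemma}\label{fill}
Every sufficiently long filling $\bar G$ acts cocompactly on a CAT(0)
cube complex $\bar Y$. Each point stabilizer is isomorphic either to some
$P_i/N_i$ or to a finite point stabilizer of the action of $G$ on $Y$.
\end{lemma}

\begin{proof}
The group $P_i$ acts on the link $L_i$ of $y_i$ with finite stabilizers
and finitely many orbits of simplices. Hence $L_i$ is locally finite, and
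only finitely many elements move a given vertex a combinatorial distance
at most $3$. Since $N_i$ is normal, in a long filling each non-trivial
element of $N_i$ moves every vertex a distance at least $4$. Then
$L_i/N_i$ is a flag simplicial complex covered by $L_i$.

The action on the barycentric subdivision of $Y$ gives a finite complex
of groups with fundamental group $G$. Replace the vertex group $P_i$ by
$P_i/N_i$. The adjacent local groups still inject, as $N_i$ acts freely
on $L_i$. We get a complex of groups with fundamental group $\bar G$. Its
local developments are those of $Y$, except that $L_i$ has been replaced
by $L_i/N_i$, so it is non-positively curved. By
\cite[III.$\mathcal C$.4.17]{BH} it is developable, and its universal
development $\bar Y$ is CAT(0). This space is the quotient of $Y$ by the
kernel of $G\to\bar G$. The kernel acts freely away from the orbits of
the $y_i$, so $\bar Y$ is a cube complex.
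\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In case (1), the group $\bar G$ is hyperbolic relative to virtually
cyclic groups, so it is hyperbolic. The cell stabilizers of $\bar Y$ are
virtually cyclic, hence quasiconvex and virtually special.
Theorem~\ref{agol} gives (1).

Next we check that long fillings are not virtually cyclic. Choose $e\ge1$
so that the law $[a^e,b^e]=1$ holds in every point stabilizer of $Y$. A
finite subgroup of $\bar G$ fixes a point of $\bar Y$, so it satisfies
this law. A virtually cyclic group has a finite normal subgroup with
quotient trivial, $\Z$ or infinite dihedral. So if $\bar G$ were
virtually cyclic, it would satisfy the law
\[
\bigl[\,[a^2,b^2]^e,\ [c^2,d^2]^e\,\bigr]=1 .
\]
But $G$ contains a non-abelian free group, so this word takes a
non-trivial value in $G$. That value survives in all long fillings by
Theorem~\ref{osin}.

Special groups embed in right-angled Artin groups \cite{HW}, and a
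non-abelian subgroup of a right-angled Artin group maps onto a free group
of rank two \cite{AM}. Thus there is a finite set $\Phi$ such that every
peripherally finite filling missing $\Phi$ is residually finite and
large. We take $\Phi$ large enough for Theorem~\ref{osin} as well.

Now let $\bar G=G(N_1,\dots,N_r)$ be any filling which misses $\Phi$, and
let $g\in\bar G$ be non-trivial. The groups $P_i/N_i$ are residually
finite. So there are normal subgroups $N_i'\supset N_i$ of finite index
in $P_i$ which still miss $\Phi$. By Theorem~\ref{osin}, applied to
$\bar G$, we can choose them so that $g$ survives in
$G(N_1',\dots,N_r')$. This quotient of $\bar G$ is residually finite and
large, which proves (2).
\end{proof}

Corollary~\ref{manifolds} is the case $N_i=\langle\alpha_i\rangle$. For
Corollary~\ref{orders}, let $P_i$ be the maximal virtually cyclic
subgroup containing $\gamma_i$. These form an almost malnormal
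quasiconvex family, so $G$ is hyperbolic relative to them
\cite{Bowditch}. The subgroup $N_i=\langle\gamma_i^{n_i}\rangle$ is
normal in $P_i$, and misses $\Phi$ when $n_i$ is large. By
Theorem~\ref{osin}, $\gamma_i$ has order $n_i$ in the filling. Residual
finiteness gives a finite quotient in which all these orders are kept.

\section{Cube complexes from closed walls}\label{cubes}

We use the following description of relative hyperbolicity
\cite{Bowditch,Hruska}. The group $G$ acts properly by isometries on a
proper geodesic hyperbolic space $Z$. It preserves a family of disjoint
open horoballs $U_p$, centered at the points $p$ of a set
$\Pi\subset\partial Z$, and acts cocompactly on their complement $Z_0$.
The stabilizers $G_p$ are the conjugates of the $P_i$. A subgroup with no
loxodromic element is finite or lies in some $G_p$.

We call $Z_0$ a \emph{thick part}. Shrinking the horoballs gives larger
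thick parts, and every bounded neighborhood of a thick part lies in a
larger one. Fix $o\in Z_0$. Fix also $\delta>0$ so that all geodesic
triangles with vertices in $\bar Z=Z\cup\partial Z$ are $\delta$-slim.
Closures of subsets of $Z$ are taken in $\bar Z$.

Choose a finite generating set of $G$ which includes generators for each
$P_i$. For $W\subset G$, let $\partial W$ be the set of edges of the
Cayley graph with exactly one end in $W$. We call $W$ a \emph{closed
wall} if:
\begin{itemize}
\item $W$ is preserved by a subgroup $H$ which has finitely many orbits
on $\partial W$, and whose orbit $Ho$ is quasiconvex in $Z$;
\item for each coset $gP_i$, either $gP_i\cap W$ or $gP_i\setminus W$ is
finite.
\end{itemize}
Note that each $H\cap G_p$ is finite, since otherwise geodesics between
points of $Ho$ would go arbitrarily deep into $U_p$. Given
$u,v\in\partial Z$, we say that $W$ \emph{separates $u$ from $v$} if
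\[
u\notin\overline{(G\setminus W)o}
\qquad\text{and}\qquad
v\notin\overline{Wo}.
\]

\begin{theorem}\label{walls}
Any two distinct points of $\partial Z$ are separated by a closed wall.
\end{theorem}

Assuming this, we build $Y$ by the method of Sageev \cite{Sageev} and
Bergeron and Wise \cite{BW}.

\begin{proof}[Proof of Theorem~\ref{complex}]
Every bi-infinite geodesic meets $Z_0$, so $G$ acts cocompactly on pairs
of distinct points of $\partial Z$. Being separated by a given wall is an
open condition on the pair. Hence there are finitely many closed walls
whose translates separate all pairs. Regard these translates as
partitions of $G$ into two halves. Each edge of the Cayley graph lies in
$\partial W$ for only finitely many of them.

Let $Y$ be the dual CAT(0) cube complex \cite{Sageev,HrW}. A vertex of
$Y$ is a choice of one half of each wall, such that any two chosen halves
meet and all but finitely many contain $1$. An edge changes the choice on
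one wall. Two walls \emph{cross} if all four intersections of their
halves are non-empty. The action on $Y$ is cocompact provided there are
finitely many orbits of families of pairwise crossing walls \cite{HrW}.

Each group $H$ is finitely generated, because $Ho$ is quasiconvex. So for
some $s$, the $s$-neighborhood $V_W$ of $\partial W$ in the Cayley graph
is connected for all our walls $W$. Suppose $V_W$ and $V_{W'}$ are
disjoint. Then each lies in one half of the other wall, say
$V_W\subset W'$ and $V_{W'}\subset W$. No edge leaves
$G\setminus(W\cup W')$, so this set is empty and the walls do not cross.

Thus a finite family of pairwise crossing walls gives pairwise
intersecting, uniformly quasiconvex sets $V_Wo$. In a hyperbolic space,
such sets all meet a ball of uniform radius. (For its center, take the
set farthest from $o$, and the point of that set nearest to $o$.) After a
translation, all the $\partial W$ therefore meet one fixed ball in the
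Cayley graph. Only finitely many walls do so, and cocompactness follows.

Let $g$ be loxodromic, and let $W$ separate its attracting fixed point
from its repelling one. Then $g^n\in W$ and $g^{-n}\notin W$ for all
$n\ge n_0$, say. The walls $g^kW$ with $|k|\le n-n_0$ are distinct, and
they separate $g^n$ from $g^{-n}$. So $g$ has unbounded orbits in $Y$.
Hence every cell stabilizer is finite or lies in some $G_p$. An edge
stabilizer also preserves a wall, and the stabilizer of a wall contains
the corresponding $H$ with finite index. Therefore edge stabilizers are
finite.

Finally, choose for each wall the half which contains all but finitely
many elements of $P_i$. Any two such halves meet. If the chosen half
omits $1$, then the wall divides $P_i$, so $\partial W$ contains an edge
of the Cayley graph of $P_i$. There are finitely many $P_i$-orbits of
such walls. In each orbit, only finitely many walls have $1$ in the
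finite part of $P_i$. So our choice is a vertex $y_i$, and it is fixed by
$P_i$. Its stabilizer lies in some $G_p$, and so equals $P_i$. An
infinite vertex stabilizer lies in a conjugate of some $P_i$. It cannot
fix two vertices, since edge stabilizers are finite. So it is the
stabilizer of a translate of $y_i$, and of no other vertex.
\end{proof}

\section{Hyperplanes and cusps}\label{setup}

It remains to prove Theorem~\ref{walls}. Let $G_0\le G$ be a subgroup of
finite index which acts freely and cocompactly on a CAT(0) cube complex
$X$ with special quotient. Let $\cH$ be the set of hyperplanes of $X$.

By Haglund and Wise \cite{HW}, we can choose these so that $G_0$ lies in
a finitely generated right-angled Coxeter group, and $X$ is an invariant
convex subcomplex of its Davis complex. Each $h\in\cH$ then determines a
reflection, and different hyperplanes give different reflections. The
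Tits representation turns this reflection into an integer matrix
$\ell(h)$, and $G_0$ acts on matrices by conjugation. So we have a linear
action of $G_0$ on some $\Z^d$, and an injective equivariant
\emph{labeling}
\[
\ell\colon\cH\to\Z^d .
\]
Passing to a subgroup of finite index, we assume that $G_0$ acts
trivially on $(\Z/3)^d$.

For $p\in\Pi$, the Flat Torus Theorem \cite[II.7.2]{BH} gives a flat
$E_p\subset X$ on which $G_0\cap G_p$ acts cocompactly. We choose these
flats equivariantly, so they form a locally finite family. Let
$T_p\le G_0\cap G_p$ be the subgroup of translations of $E_p$. A
hyperplane $h$ which meets $E_p$ without containing it crosses $E_p$
along an affine hyperplane. We call the orbit $T_ph$ of such an $h$ a
\emph{pencil at $p$}. Pencils are infinite, and they fall into finitely
many $G_0$-orbits. Every long geodesic in $X$ crosses a hyperplane, so
every line in $E_p$ is transverse to the members of some pencil at $p$.

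Fix a vertex $x_0\in X$ and a $G_0$-equivariant map $\iota\colon X\to Z$
which sends a bounded fundamental domain containing $x_0$ to $o$. A bound
on either of $d(x,y)$ and $d(\iota x,\iota y)$ gives a bound on the
other. The set $\iota(E_p)$ is at uniformly bounded Hausdorff distance
from the horosphere $\partial U_p$. We will often use the following
standard comparison of geodesics \cite[\S\S7--8]{Hruska}.

\begin{lemma}\label{morse}
For each thick part $Z_0$ there is a $D$ such that, for all $x,y\in X$,
every point of $[\iota x,\iota y]\cap Z_0$ is within $D$ of
$\iota([x,y])$.
\end{lemma}

For $h\in\cH$, let $S_h$ be the closure in $\bar Z$ of the set
\[
S_h^0=\iota(h)\cup\{p\in\Pi : h\cap E_p\ne\emptyset\}.
\]
The \emph{hull} $\hat h\subset Z$ is the union of all geodesics with both
endpoints in $S_h$.

\begin{lemma}\label{hulls}
\begin{enumerate}
\item For each thick part $Z_0$ there is a $\mu$ such that
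$\hat h\cap Z_0$ lies within $\mu$ of $\iota(h)$ for all $h$.
\item A bounded subset of $Z$ meets $\hat h$ for only finitely many $h$.
\item The horoballs can be chosen so that $\hat h$ meets $U_p$ only when
$p\in S_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each point of $\hat h$ is within $2\delta$ of a geodesic with endpoints
in $S_h^0$. That geodesic lies within $2\delta$ of the union of a segment
$[\iota x,\iota y]$ with $x,y\in h$, and at most two rays of the form
$[\iota x,p)$ with $x\in h\cap E_p$. Up to $G_0$ there are finitely many
such pairs $(\iota x,p)$, so these rays leave any given thick part for
good after a bounded time. The segment is handled by Lemma~\ref{morse},
since $h$ is convex. This proves (1). Part (2) follows, because a bounded
set lies in some thick part.

If $\hat h$ meets $U_p$, then it meets $\partial U_p$, so $\iota(h)$
comes within $\mu$ of $\partial U_p$. Up to $G_0$ there are finitely many
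such pairs $(h,p)$. If $p$ is not in the closed set $S_h$, then $\hat h$
avoids a neighborhood of $p$ in $\bar Z$, and so misses a smaller
horoball. Shrinking the horoballs to deal with these finitely many pairs
gives (3).
\end{proof}

From now on the horoballs, and hence $Z_0$, are fixed as in (3).

\section{Building closed walls}\label{build}

Given $\cA\subset\cH$, call $h,h'\in\cA$ \emph{adjacent} if
$S_h\cap S_{h'}\neq\emptyset$. The components of the resulting graph are
the \emph{clusters} of $\cA$. For a cluster $\cC$, put
$S_\cC=\bigcup_{h\in\cC}S_h$. Our closed wall will be a complementary
region of a cluster. We need two lemmas, which are proved in
Section~\ref{lemmas}.

\begin{lemma}\label{sparse}
There is an integer $m\ge2$ with the following property. Given a finite
set $\cF\subset\cH$ and a hyperplane $h_0\notin\cF$, there is a set
$\cA\subset\cH$, invariant under a subgroup $K$ of finite index in $G_0$,
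such that:
\begin{enumerate}
\item $\cA$ meets every pencil;
\item $\cA$ contains $h_0$ and is disjoint from $\cF$;
\item $|\cA\cap g\cF|\le m$ for all $g\in G_0$.
\end{enumerate}
\end{lemma}

It is essential that $m$ does not depend on $\cF$, since the finite set
in the next lemma depends on $m$.

\begin{lemma}\label{cluster}
There are a constant $\lambda$ and a finite set $\cF_0\subset\cH$ with
the following property. Suppose $|\cA\cap g\cF_0|\le m$ for all
$g\in G_0$, and let $\cC$ be a cluster of $\cA$. Then every geodesic with
endpoints in $S_\cC$ lies within $\lambda$ of
$\bigcup_{h\in\cC}\hat h$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{walls}]
Let $u,v\in\partial Z$ be distinct. Fix a metric on the compact space
$\bar Z$, and let $\epsilon$ be a quarter of the distance from $u$ to
$v$. Call a subset of $\bar Z$ \emph{small} if its diameter is at most
$\epsilon$. Choose $R$ so that the endpoints of any geodesic missing the
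ball $B(o,R)$ form a small set.

For $h\in\cH$, let $h^+$ be the closed half-space which does not contain
$x_0$. It is convex. Apply Lemma~\ref{morse} to a thick part containing
$B(o,R)$. We see that if $\iota(h^+)$ is not small, then $h$ passes
within a bounded distance of $x_0$. So there is a finite set
$\cF\supset\cF_0$ which contains every $h$ for which $\iota(h^+)$ is not
small, and every $h$ whose hull meets $B(o,R+\lambda)$.

Next we choose $h_0\notin\cF$. If $v\in\Pi$, take $h_0$ in a pencil at
$v$, so that $v\in S_{h_0}$. Otherwise we use:

\begin{claim}
If $v\notin\Pi$, there are infinitely many $h$ with
$v\in\overline{\iota(h^+)}$ and
$v\notin\overline{\iota(X\setminus h^+)}$.
\end{claim}

Take vertices $x_n$ with $\iota x_n\to v$. After passing to a
subsequence, combinatorial geodesics from $x_0$ to $x_n$ converge to a
ray. Each of the infinitely many hyperplanes crossed by this ray has
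$v\in\overline{\iota(h^+)}$. Since $v\notin\Pi$, a ray $[o,v)$ contains
points $z_k\in Z_0$ which tend to $v$. Suppose $v$ is in the closure of
the images of both sides of $h$. Both sides are convex. So by
Lemma~\ref{morse}, for all large $k$ the point $z_k$ is within a uniform
distance of both images, and hence of $\iota(h)$. The number of
hyperplanes this close to a point of $Z_0$ is uniformly bounded. So only
finitely many $h$ behave in this way, and the claim follows.

Let $\cA$ and $K$ be given by Lemma~\ref{sparse}, and let $\cC$ be the
cluster containing $h_0$. Define
\[
A=X\setminus\bigcup_{h\in\cC}h^+ .
\]
This is the component of $X\setminus\bigcup_{h\in\cC}h$ which contains
$x_0$. It is open and convex. Its frontier $\partial A$ is non-empty and
lies in the union of the members of $\cC$. Let $H\le K$ be the subgroup
which preserves both $\cC$ and $A$.

The group $H$ acts cocompactly on $\partial A$. Indeed, $\partial A$ is
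at bounded Hausdorff distance from the set of oriented edges leaving $A$.
If $g\in K$ takes one such edge to another, then it takes a member of
$\cC$ to a member of $\cC$, and so preserves the cluster $\cC$. It also
takes a vertex of $A$ into $A$, so $g\in H$. Since $K$ has finitely many
orbits of oriented edges, cocompactness follows.

We now look at how $A$ meets the cusps. Write $\cN_s$ for
$s$-neighborhoods in $X$.

\begin{claim}\label{cusps}
For each $s$, the sets $\partial A\cap\cN_s(E_p)$ have diameter bounded
independently of $p$. Either $A$ or its complement meets $\cN_s(E_p)$ in
a bounded set. If $p\in S_\cC$, then $A$ does.
\end{claim}

First suppose $p\in S_\cC$. Then every member of $\cA$ which meets $E_p$
belongs to $\cC$. So $\cC$ contains an orbit of $K\cap T_p$ from each
pencil at $p$. Hence the number of members of $\cC$ separating two points
$e,e'\in E_p$ tends to infinity with $d(e,e')$. If $e$ and $e'$ are
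within $s$ of points $a,a'\in A$, then each of these hyperplanes meets
$[e,a]$ or $[e',a']$. This bounds their number in terms of $s$. Thus
$A\cap\cN_s(E_p)$ is bounded for every $s$, and so is
$\partial A\cap\cN_s(E_p)$.

Now suppose $p\notin S_\cC$. By Lemma~\ref{hulls}(3), no hull of a member
of $\cC$ meets $U_p$. If $\partial A\cap\cN_s(E_p)$ were unbounded, then
geodesics between points of its image would go arbitrarily deep into
$U_p$. This contradicts Lemma~\ref{cluster}. Moreover $E_p$ meets no
member of $\cC$, so it lies in $A$ or in its complement. A point of
$\cN_s(E_p)$ on the other side is within $s$ of the bounded set
$\partial A\cap\cN_s(E_p)$.

Finally, the $p$ for which $\partial A\cap\cN_s(E_p)$ is non-empty fall
into finitely many $H$-orbits. So the bound on the diameter is uniform,
and the claim is proved.

\begin{claim}\label{qc}
The set $\iota(\partial A)$ is quasiconvex in $Z$.
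\end{claim}

Let $x,y\in\partial A$, and let $z\in[\iota x,\iota y]\cap Z_0$. By
Lemma~\ref{morse}, $z$ is uniformly close to $\iota x'$ for some
$x'\in[x,y]\subset A\cup\partial A$. By Lemma~\ref{cluster}, and
Lemma~\ref{hulls}(1) for a larger thick part, $z$ is also uniformly close
to $\iota(h)$ for some $h\in\cC$. A shortest path from $x'$ to $h$ then
has bounded length, and it meets $\partial A$. So $z$ is uniformly close
to $\iota(\partial A)$.

The rest of $[\iota x,\iota y]$ consists of arcs in horoballs. The two
ends of an arc in $U_p$ are uniformly close to both $\iota(\partial A)$
and $\iota(E_p)$. By Claim~\ref{cusps} the arc has bounded length. This
proves the claim.

\begin{claim}\label{sep}
We have $u\notin\overline{\iota(X\setminus A)}$ and
$v\notin\overline{\iota(A)}$.
\end{claim}

Since $\cC$ misses $\cF$, Lemma~\ref{cluster} shows that geodesics with
endpoints in $S_\cC$ miss $B(o,R)$. So $S_\cC$ is small. Each
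$\iota(h^+)$ with $h\in\cC$ is small and meets $S_\cC$, and $v$ is within
$\epsilon$ of $S_{h_0}$. Therefore $\iota(X\setminus A)$ lies within
$3\epsilon$ of $v$, which gives the first statement.

If $v\notin\Pi$, the second statement holds because
$A\subset X\setminus h_0^+$. Suppose that $v\in\Pi$, and that
$\iota a_n\to v$ with $a_n\in A$. The segments $[o,\iota a_n]$ go
arbitrarily deep into $U_v$, so they leave $U_v$ at an unbounded set of
points of $\partial U_v$. By Lemma~\ref{morse} and the convexity of $A$,
these points are uniformly close to $\iota(A)$. Then $A\cap\cN_s(E_v)$ is
unbounded for some $s$. As $v\in S_\cC$, this contradicts
Claim~\ref{cusps}.

To finish, choose a $G_0$-equivariant map $f$ from $G$ to the vertices of
$X$, and set $W=f^{-1}(A)$. The map $f$ is a quasi-isometry, and
$\iota f(g)$ is uniformly close to $go$. So $H$ has finitely many orbits
on $\partial W$, and $Ho$ is quasiconvex by Claim~\ref{qc}. Each
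$f(gP_i)$ lies in a bounded neighborhood of some $E_p$, so
Claim~\ref{cusps} shows that $W$ is a closed wall. By Claim~\ref{sep} it
separates $u$ from $v$.
\end{proof}

\section{Congruence covers and broken geodesics}\label{lemmas}

We now prove the two lemmas used in the last section.

\begin{proof}[Proof of Lemma~\ref{sparse}]
We show that $m=2d^2+1$ works. Let $q$ be a large power of $3$, and let
$K$ be the kernel of the action of $G_0$ on $(\Z/q)^d$. Its index is at
most $q^{d^2}$.

First we count the labels of a pencil modulo $q$. Given a pencil $T_ph$,
choose $t\in T_p$ with $th\ne h$. Put $w=\ell(th)-\ell(h)$, which is
non-zero. The element $t$ acts on $\Z^d$ by a matrix $\tau=I+3\beta$ with
$\beta$ integral, and
\[
\ell(t^nh)-\ell(h)=(I+\tau+\dots+\tau^{n-1})\,w
=n\left(\sum_{k=1}^{n}\binom{n-1}{k-1}\frac{3^{k-1}}{k}\,
\beta^{k-1}\right)w .
\]
For $k\ge2$, the number $3^{k-1}/k$ is divisible by $3$ in the $3$-adic
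integers. So the matrix in parentheses is invertible over that ring. Let
$3^e$ be the largest power of $3$ dividing $w$. It follows that the orbit
of $\ell(h)$ modulo $q$ under $t$ has exactly $q/3^e$ elements. There are
finitely many orbits of pencils. So there are constants $c,C>0$,
independent of $q$, such that the pencils give at most $Cq^{d^2}$
different sets of labels modulo $q$, each of size at least $cq$.

Take $q$ so large that the members of $\cF\cup\{h_0\}$ have distinct
labels modulo $q$. Then so do the members of each $g\cF$, and these
translates give at most $q^{d^2}$ different sets of labels.

Choose a random set $\Omega\subset(\Z/q)^d$ by including each element
independently with probability $q^{-1/2}$. Then:
\begin{itemize}
\item The probability that $\Omega$ misses all the labels of some pencil
is at most $Cq^{d^2}\exp(-c\sqrt q)$.
\item The probability that $\Omega$ contains a label of $\cF$ is at most
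$|\cF|\,q^{-1/2}$.
\item The probability that $\Omega$ contains at least $m$ labels of some
$g\cF$ is at most $q^{d^2}|\cF|^mq^{-m/2}=|\cF|^mq^{-1/2}$.
\end{itemize}
All three bounds tend to zero as $q\to\infty$. So for large $q$ there is
an $\Omega$ for which none of these events occurs. Add the label of $h_0$
to $\Omega$, and let $\cA$ be the set of hyperplanes whose label modulo
$q$ lies in $\Omega$. This set is $K$-invariant and satisfies (1)--(3).
\end{proof}

The second lemma rests on a fact about broken geodesics. It is a
deterministic relative of the scale-by-scale arguments used in fractal
percolation \cite{CCD}. Set $\lambda=(2m+1)\delta$. By convention, the
geodesic from a point of $\partial Z$ to itself is empty.

\begin{lemma}\label{broken}
Let $a_0,\dots,a_k\in\bar Z$, and let $\sigma_i$ be a geodesic from
$a_{i-1}$ to $a_i$. Suppose that each closed ball of radius $2\lambda$
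meets $\sigma_i$ for at most $m$ indices $i$. Then every geodesic from
$a_0$ to $a_k$ lies within $\lambda$ of $\bigcup\sigma_i$.
\end{lemma}

\begin{proof}
We induct on $k$, the case $k=1$ being clear. Let $z\in[a_0,a_k]$, and
let $J$ be the set of $i$ with $d(z,\sigma_i)\le2\lambda$. The triangle
with vertices $a_0,a_{k-1},a_k$ is $\delta$-slim, so by induction $z$ is
within $\lambda+\delta$ of some $\sigma_i$. Thus $1\le|J|\le m$.

Replace each maximal run of consecutive $\sigma_i$ with $i\notin J$ by a
single geodesic with the same endpoints. Each run has fewer than $k$
terms, so by induction the new geodesics are at distance more than
$\lambda$ from $z$. We now have a path from $a_0$ to $a_k$ made of at
most $2m+1$ geodesics. By slimness, $z$ is within
$(2m+1)\delta=\lambda$ of one of them, and this one must be a $\sigma_i$
with $i\in J$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cluster}]
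Choose $R_0$ so that every ball of radius $2\lambda$ which meets $Z_0$
lies in a $G_0$-translate of $B(o,R_0)$. Let $\cF_0$ be the set of
hyperplanes whose hulls meet $B(o,R_0)$. It is finite by
Lemma~\ref{hulls}(2).

Let $a,b\in S_\cC$. Take a shortest sequence $h_1,\dots,h_k$ in $\cC$
with $a\in S_{h_1}$, with $b\in S_{h_k}$, and with consecutive terms
adjacent. Then the $h_i$ are distinct, and no point lies in three of the
sets $S_{h_i}$. Put $a_0=a$ and $a_k=b$, and choose
$a_i\in S_{h_i}\cap S_{h_{i+1}}$ for $0<i<k$. A geodesic $\sigma_i$ from
$a_{i-1}$ to $a_i$ lies in $\hat h_i$.

Consider a ball of radius $2\lambda$, and those $h_i$ for which
$\sigma_i$ meets it. If the ball meets $Z_0$, then these $h_i$ all lie in
one translate $g\cF_0$, so there are at most $m$ of them. Otherwise the
ball lies in a horoball $U_p$. Then each of these $h_i$ has
$p\in S_{h_i}$ by Lemma~\ref{hulls}(3), so there are at most two of them.
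Hence Lemma~\ref{broken} applies, and gives the result.
\end{proof}

This completes the proof of Theorem~\ref{walls}, and with it the proofs
of Theorems~\ref{complex} and~\ref{main}.

\section{Further questions}

\begin{enumerate}
\item When some $P_i/N_i$ has rank at least two, we have shown that
$\bar G$ is residually finite and large, but not that it is virtually
special. Is it? In particular, are the groups in
Corollary~\ref{manifolds} linear? One would need further walls which
cross the core tori of the filling.

\item How long must a filling be? Our proof gives no explicit set $\Phi$.
For most Fuchsian groups, the bound on the exponent in \cite{DT} is at
most $7$. In Corollary~\ref{manifolds}, is there a bound on the lengths
of the excluded slopes which depends only on the dimension?
\end{enumerate}

\end{document}
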